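\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\calH}{\mathcal H}
\newcommand{\calB}{\mathcal B}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Admissibility of Matrix Hamiltonians]{The Sharp Range of Admissibility for Matrix Hamiltonians at NLS Ground States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the matrix Hamiltonian obtained by linearizing the nonlinear Schr\"odinger equation about its ground state in dimension $d\ge2$. For energy subcritical powers, we prove that it is free of embedded eigenvalues, internal modes and endpoint resonances if and only if the power is $L^2$ critical or supercritical. The proof uses no numerical computation. We also show that the conjectured absence of embedded eigenvalues at ground states fails for general nonlinearities: in every dimension $d\geq2$ there is a smooth nonlinearity whose unique positive soliton has one.
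\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the nonlinear Schr\"odinger equation (NLS)
\[
i\psi_t+\Delta\psi+g(|\psi|^2)\psi=0,\qquad x\in\R^d,
\]
and a soliton $e^{it}R(x)$, where $R$ is a positive, radial, decaying solution of
\begin{equation}\label{sol}
\Delta R-R+g(R^2)R=0 .
\end{equation}
Perturbations of the soliton are governed to leading order by
\[
\calH=\begin{pmatrix}-\Delta+1-V_1&-V_2\\ V_2&\Delta-1+V_1\end{pmatrix},
\quad V_2=g'(R^2)R^2,\quad V_1=g(R^2)+V_2 .
\]
The spectrum of $\calH$ is symmetric about $0$, and its essential spectrum is $(-\infty,-1]\cup[1,\infty)$. Put $L_\pm=-\Delta+1-V_1\mp V_2$. In terms of the sum and the difference of the two components, the eigenvalue equation for $\calH$ is
\begin{equation}\label{sys}
L_+u=\mu v,\qquad L_-v=\mu u .
\end{equation}
We only consider real $\mu$, so all functions may be taken real.

Proofs of asymptotic stability, and constructions of stable manifolds such as \cite{Sch}, rest on dispersive estimates for $\calH$. These are simplest when $\calH$ is admissible in the following sense, used in \cite{MS}.

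\begin{defn}
An \emph{endpoint state} is a nonzero bounded solution of \eqref{sys} with $\mu=1$ which, if $d\ge3$, tends to zero at infinity. This covers both eigenfunctions and resonances at the endpoint. An \emph{internal mode} is an eigenvalue in $(0,1)$. We call $\calH$ \emph{admissible} if it has no eigenvalue in $(1,\infty)$, no endpoint state and no internal mode.
\end{defn}

Admissibility has been verified in a limited number of cases, mostly for $g(s)=s^\sigma$. For $d=1$ and $\sigma\ge2$ it is due to Perelman \cite{Per} and Krieger--Schlag \cite{KS}. Marzuola and Simpson \cite{MS} gave a numerically assisted proof that there are no embedded eigenvalues or endpoint resonances for $d=3$, $\sigma=1$. Asad and Simpson \cite{AS} extended this to an interval of powers around $\sigma=1$. Rigorous proofs for the $3d$ cubic equation, partly computer assisted, are due to Costin--Huang--Schlag \cite{CHS} and D.~Li--Yang \cite{LY1,LY2}. Z.~Li \cite{ZL} treated the critical power $\sigma=2/d$ for $d\le10$. Most recently, Kim \cite{Kim} excluded eigenvalues in $(1,\infty)$ for all $d$ and all energy subcritical or critical powers; his theorem does not address internal modes or the endpoints. For $\sigma$ slightly below $2/d$ there is an internal mode, by the work of Chang, Gustafson, Nakanishi and Tsai \cite{CGNT}.

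For general $g$, it has been conjectured that ground states never have embedded eigenvalues; see Erdo\u{g}an--Schlag \cite{ES} and Cuccagna--Maeda \cite{CM}. Collot, Germain and Pacherie \cite{CGP} proved this for $d=1$.

\subsection{Main Results}

Our first result decides admissibility for every energy subcritical power.

\begin{thm}\label{T1}
Let $d\ge2$ and $g(s)=s^\sigma$, with $\sigma>0$ and $(d-2)\sigma<2$. Then $\calH$ is admissible if and only if $\sigma\ge2/d$. More precisely:
\begin{enumerate}
\item[(a)] $\calH$ has no eigenvalue in $(1,\infty)$.
\item[(b)] If $\sigma\ge2/d$, then $\calH$ has no internal mode and no endpoint state.
\item[(c)] If $\sigma<2/d$, then $\calH$ has an internal mode with a radial eigenfunction.
\end{enumerate}
\end{thm}

Part (a) is Kim's theorem, and we include a short proof for completeness. The new statements are (b) and (c). No symmetry is assumed in (a) or (b).

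The usual route to (b), following \cite{Per,Sch}, is to show that $L_\pm$ have no spectrum in $(0,1)$. That route cannot cover our range: Demanet and Schlag \cite{DS} found numerically that for $d=3$ this gap property ends at $\sigma\approx0.914$. We instead bound $R^{2\sigma}$ pointwise by the conformal factor of a round sphere, with an explicit constant. This controls $L_-$ and the nonradial part of $L_+$. The radial part of $L_+$ is controlled on the orthogonal complement of $R$ by a sign argument.

Our second result disproves the conjecture for general $g$ in every dimension left open by \cite{CGP}.

\begin{thm}\label{T2}
Let $d\ge2$ and $\mu>1$. There is a bounded $g\in C^\infty([0,\infty))$, vanishing near $0$, with the following properties. Up to translation, \eqref{sol} has exactly one positive solution tending to zero at infinity, and $\mu$ is an eigenvalue of the corresponding $\calH$.
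\end{thm}

\begin{rem}
For this $g$ a least action solution exists and is positive \cite{BL,BGK}. By uniqueness, the soliton of Theorem \ref{T2} is therefore also the ground state in the variational sense.
\end{rem}

\subsection{Organization of Results}

Section \ref{s2} contains the estimates on the soliton. Section \ref{s3} proves Theorem \ref{T1}(a), and Section \ref{s4} proves Theorem \ref{T1}(b). Theorem \ref{T1}(c) and Theorem \ref{T2} are proved in Section \ref{s5}.

\section{Properties of the Soliton}\label{s2}

Until Section \ref{s52}, $d$ and $g$ are as in Theorem \ref{T1}. Set
\[
\beta=1/\sigma,\qquad \kappa=2\beta+2-d>0,\qquad V=R^{2\sigma},\qquad M=\|R\|^2,
\]
where $\|\cdot\|$ is the $L^2$ norm. Thus $\sigma\ge2/d$ means $\beta\le d/2$, or equivalently $\kappa\le2$. We have $L_-=-\Delta+1-V$ and $L_+=L_--2\sigma V$.

\subsection{Known Facts}

We use the following classical results of Weinstein \cite{W} and Kwong \cite{Kw}, collected in \cite[Section 2]{CGNT}. The soliton is unique, $R'<0$ for $r>0$, and $k=-R'/R\to1$ as $r\to\infty$. On radial functions, $L_+$ has exactly one eigenvalue in $(-\infty,0]$. The operator $L_-$ is coercive on $R^\perp$. If $\sigma<2/d$, then $L_+$ is coercive on the radial functions in $R^\perp$.

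Let $\Lambda=\frac d2+x\cdot\nabla$ and $R_1=\beta R+x\cdot\nabla R$. Then $\Lambda R\perp R$, and
\begin{equation}\label{ids}
\begin{gathered}
L_-R=0,\qquad L_+R=-2\sigma VR,\qquad L_+\partial_jR=0,\\
L_+R_1=-2R,\qquad L_-(|x|^2R)=-4\Lambda R .
\end{gathered}
\end{equation}
The Pohozaev identities and \eqref{ids} give
\begin{equation}\label{poh}
\|\nabla R\|^2=\ip{VR}{\Lambda R}=\frac{dM}{\kappa},\qquad
\ip{L_+\Lambda R}{\Lambda R}=\frac{d(2\beta-d)}{\beta\kappa}M .
\end{equation}

For radial functions put
\[
m=r^{d-1}R^2,\qquad \Delta_Rh=m^{-1}(mh')',\qquad y=\sigma rk .
\]
Then $L_-(Rh)=-R\Delta_Rh$ and $R_1=\beta(1-y)R$. Hence
\begin{equation}\label{yeq}
\Delta_Ry=2\sigma V(1-y)-2\sigma .
\end{equation}

\subsection{Monotonicity}

Write $\dot f=rf'$, let $t=\sigma r^2$, and define $q$ by
\begin{equation}\label{ydot}
\dot y=y(2-y+q).
\end{equation}
Since $R''(0)<0$, the function $q$ is smooth and $q(0)=0$. The Riccati equation $k'=k^2-(d-1)k/r+V-1$ becomes
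\begin{equation}\label{tV}
tV=y\,[d-(\beta+1)y+q]+t .
\end{equation}
Differentiating this and using $\dot V=-2yV$, we find
\begin{equation}\label{qdot}
\dot q=\kappa y-2t+q\,[(2\beta+1)y-d-q].
\end{equation}

\begin{lem}\label{mono}
For $r>0$ we have $0\le q\le y$ and $y'>0$. Moreover, $V$ is a strictly decreasing, strictly convex function of $y$.
\end{lem}

The monotonicity of $y$ is classical \cite{Kw}.

\begin{proof}
Let $F=r^{d-2}R^2y$. From \eqref{ydot}--\eqref{qdot},
\begin{gather*}
(y/t)^{\cdot}=(q-y)\,y/t,\\
(Fq)^{\cdot}=Ft\,(\kappa y/t-2),\qquad (F(q-y))^{\cdot}=2Ft\,(\beta y/t-V).
\end{gather*}
Both $Fq$ and $F(q-y)$ vanish at $0$ and at $\infty$. On a maximal interval where $q<0$, the ratio $y/t$ decreases, so the derivative of $Fq$ can only change sign from $+$ to $-$. As $Fq$ vanishes at both ends, it cannot be negative there. On a maximal interval where $q>y$, the function $\beta y/t-V$ increases, and the same argument shows that $F(q-y)$ cannot be positive. Hence $0\le q\le y$.

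By \eqref{ydot}, $y'>0$ wherever $0<y\le1$. Since $y\to\infty$, there is a unique $r_0$ with $y(r_0)=1$. For $r\ge r_0$, \eqref{yeq} gives $(my')'<0$. Since $my'\to0$, we have $y'>0$ there too. In particular, $\Gamma:=2-y+q>0$.

Next we show that $\dot q\ge0$. Differentiating \eqref{qdot},
\[
\ddot q=[(2\beta+1)y-d-2q]\,\dot q+t\,\Xi,\qquad
\Xi=\frac yt\,\Gamma\,\big(\kappa+(2\beta+1)q\big)-4 .
\]
Suppose that $\dot q<0$ on a maximal interval $(r_1,r_2)$. Then $r_1>0$, because $q\ge0=q(0)$. Also $r_2<\infty$, because $q>y-2\to\infty$. Hence $\Xi(r_1)\le0\le\Xi(r_2)$. But on $(r_1,r_2)$ the three positive factors in $\Xi$ are nonincreasing, and $\Gamma$ strictly decreases. This is a contradiction.

Finally, $dV/dy=-2V/\Gamma$ and $(\Gamma/V)^{\cdot}=(y\Gamma+\dot q)/V>0$.
\end{proof}

\subsection{Comparison with a Sphere}

With $y(r_0)=1$ as above, let
\[
z=\frac{r_0^2-r^2}{r_0^2+r^2},\qquad
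\Omega=\frac{4r_0^2}{(r_0^2+r^2)^2}=\frac{(1+z)^2}{r_0^2}=\frac{1-z^2}{r^2}.
\]
Under stereographic projection, $\Omega\,dx^2$ is the metric of the unit sphere $S^d$, and $z$ is the height function.

\begin{prop}\label{bubble}
Let $\sigma\ge2/d$ and $A=\frac d2+\frac25$. Then $y\le1-z$ for $r\le r_0$, and
\[
V<\beta A\,\Omega\quad\text{on }\R^d .
\]
\end{prop}

\begin{proof}
The function $1-z$ solves \eqref{ydot} with $q$ replaced by $0$, and equals $1$ at $r_0$. Since $q\ge0$, we get $y\le1-z$ for $r\le r_0$ and $y\ge1-z$ for $r\ge r_0$. Now
\[
(\log(V/\Omega))^{\cdot}=2(1-z-y),
\]
so $V/\Omega$ is largest at $r_0$. By \eqref{tV}, its value there is
\[
r_0^2V(r_0)=\beta\,[d-\beta-1+(q+t)(r_0)] .
\]
For $y\le1$ we have
\[
(2\beta+1)y-d\le\kappa-2+y\le\frac{\kappa y}{2-y}.
\]
The second inequality is $2\kappa(1-y)\le(2-y)^2$, which holds as $\kappa\le2$. By \eqref{qdot} and $q\ge0$,
\[
(q+t)^{\cdot}\le\kappa y+\frac{\kappa yq}{2-y}=\frac{\kappa\dot y}{2-y}.
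\]
Thus $(q+t)(r_0)\le\kappa\log2<0.7\kappa$. It remains to note that
\[
d-\beta-1+0.7\kappa=0.3d+0.4\beta+0.4\le A. \qedhere
\]
\end{proof}

\section{Absence of Embedded Eigenvalues}\label{s3}

\begin{proof}[Proof of Theorem \ref{T1}(a)]
Let $\mu>1$, and let $(u(r),v(r))Y_\ell$ be a nonzero component of an $L^2$ solution of \eqref{sys}, where $Y_\ell$ is a spherical harmonic of degree $\ell$. Up to integrable coefficients at infinity, $r^{(d-1)/2}(u\pm v)$ solve $f''=(1\mp\mu)f$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, the solutions that are square integrable at infinity form a line. After normalization,
\[
r^{(d-1)/2}e^{\sqrt{1+\mu}\,r}(u,v)\to(1,-1).
\]

For $\ell\ge1$ we propagate these signs inward, an idea from \cite{CGP}. Both $L_\pm$ are nonnegative on this harmonic, because $R>0$ and $-R'>0$. Let $\rho$ be the largest zero of $uv$, or $\rho=0$ if there is none. One of $uY_\ell\mathbf 1_{r>\rho}$ and $vY_\ell\mathbf 1_{r>\rho}$ lies in $H^1$. The quadratic form of $L_+$, respectively $L_-$, takes on it the value $\mu\int_{r>\rho}uvY_\ell^2<0$. This is impossible.

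For $\ell=0$, write $u=Rh$ and $v=-R\theta$. Then $h,\theta>0$ for large $r$, and
\[
\Delta_Rh+2\sigma Vh=\mu\theta,\qquad m\theta'=-\mu J,\qquad J(r):=\int_r^\infty mh .
\]
Since $J(0)=0$, there is a largest zero $\rho\ge0$ of $J$. Then $h(\rho)\le0$, and $J,\theta>0$ on $(\rho,\infty)$. For $a\ge\rho$ and $b\in\R$, Green's formula and \eqref{yeq} give
\begin{multline*}
2\sigma\int_a^\infty mh\,[(1-b)V-1]\\
=\mu\int_a^\infty m\theta\,(y-b)+m\,[h'(y-b)-hy'](a).
\end{multline*}
If $\rho\le r_0$, take $a=\rho$ and $b=y(\rho)\le1$. The left side is $2\sigma(1-b)\int_\rho^\infty JV'\le0$, while the right side is positive. If $\rho>r_0$, take $b=1$ and let $a\ge\rho$ be the largest zero of $h$. Then the left side is negative and the right side is positive. Both cases are impossible.
\end{proof}

\section{Bilinear Forms and the Spectral Gap}\label{s4}

Let $\calE$ be the completion of $C_c^\infty(\R^d)$ in the norm $(\int|\nabla f|^2+\Omega f^2)^{1/2}$. This is $\dot H^1$ if $d\ge3$, and it contains the constants if $d=2$. On $\calE$ define
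\[
\calB_-(f)=\int|\nabla f|^2-Vf^2,\qquad
\calB_+(f)=\int|\nabla f|^2-(1+2\sigma)Vf^2 .
\]
For $0<\mu\le1$ put
\[
\calQ_\mu(u,v)=\calB_+(u)+\calB_-(v)+\mu\|u-v\|^2+(1-\mu)(\|u\|^2+\|v\|^2).
\]
On $H^1\times H^1$ this equals $\ip{L_+u}u+\ip{L_-v}v-2\mu\ip uv$. For $\mu=1$ the last term is absent, and we only require $u+v\in\calE$ and $u-v\in H^1$. If $u\perp R$, then
\begin{equation}\label{shift}
\calQ_\mu(u,v+cR)=\calQ_\mu(u,v)\qquad\text{for all }c\in\R .
\end{equation}
In the rest of this section, $\sigma\ge2/d$.

\subsection{The Index of the Forms}

We recall the standard consequence of stereographic projection, used for instance in \cite{BE}. The eigenvalues of $-\Delta f=c\,\Omega f$ in $\calE$ are
\[
c_N=\big(\tfrac d2+N\big)\big(\tfrac d2+N-1\big),\qquad N\ge0 .
\]
The eigenfunctions are $\Omega^{(d-2)/4}$ times the spherical harmonics of degree $N$ on $S^d$, and they are complete. Put $C_*=(\frac d2+2)A$. Then
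\begin{equation}\label{consts}
\beta A<c_1,\qquad (1+2\sigma)V<C_*\Omega,\qquad c_2-C_*=0.3(d+4)>0 .
\end{equation}

\begin{lem}\label{index}
We have $\calB_-\ge0$ on $\calE\cap R^\perp$. On the functions in $\calE$ with zero spherical means, $\calB_+$ is positive definite on a subspace of codimension $d$.
\end{lem}

\begin{proof}
By Proposition \ref{bubble} and \eqref{consts}, $\calB_-$ is positive definite once the mode $N=0$ is removed. Since $R$ is an eigenfunction of $-\Delta-V$ with eigenvalue $-1$, a negative direction in $R^\perp$ would span with $R$ a negative plane. This is impossible. Likewise, $\calB_+$ is positive definite once the modes $N\le1$ are removed. These are spanned by two radial functions and $d$ functions with $\ell=1$.
\end{proof}

The count just made allows two radial directions for $\calB_+$, which is one too many. The next proposition removes the extra one.

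\subsection{The Constrained Radial Problem}

\begin{prop}\label{radial}
Let $0<\alpha\le1$ and $c\in\R$. Let $u\in\calE$ be radial, with $u\in L^2$ if $\alpha<1$. If $u\perp R$ and $(L_+-\alpha)u=-cR$, then $u=0$.
\end{prop}

Put $\omega=2\sigma V+\alpha$, which is positive and strictly decreasing. We need two solutions of
\begin{equation}\label{hom}
\Delta_R\phi+\omega\phi=0 .
\end{equation}
Let $\phi_0$ be the regular solution with $\phi_0(0)=1$. Let $\phi_\infty=U/R$, where $U$ is the solution of $(L_+-\alpha)U=0$ that is positive near infinity and decays exponentially if $\alpha<1$, or behaves like $r^{2-d}$ if $\alpha=1$.

\begin{lem}\label{inside}
On $(0,r_0]$ we have $S(r):=\int_0^rm\phi_0>0$ and $\phi_0'<0$.
\end{lem}

\begin{proof}
Suppose that $S$ has a first positive zero $\rho\le r_0$. Then $\phi_0(\rho)\le0$. Define
\[
\eta=\frac{(r_0^2+r^2)^{-d/2}}R,\qquad \xi=rz\eta,\qquad
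\psi(r)=\int_r^\rho\xi,\qquad G=\Delta_R\psi+\omega\psi .
\]
We claim that $G'>0$ on $(0,\rho)$.

The function $R\xi\,x_1/r$ is an eigenfunction with $N=2$. Also,
\[
(\Delta_R\psi)'=-\Delta_R\xi+\Big(\frac{d-1}{r^2}+2k'\Big)\xi .
\]
Therefore
\begin{equation}\label{Gp}
G'=\big[c_2\Omega-(1+2\sigma)V+1-\alpha+2k'\big]\xi-|\omega'|\psi .
\end{equation}
On $(0,r_0)$ we have $y\le1-z$ and $0<z<1$. Hence
\[
r^2\Omega=1-z^2\ge2yz,\qquad r^2k'=\beta y(1-y+q)\ge\beta yz .
\]
By Proposition \ref{bubble}, and since $A>1$ and $\beta\le d/2$, the bracket in \eqref{Gp} is at least
\[
2\,[c_2-(\beta+2)A+\beta]\,\frac{yz}{r^2}\ge2\Big[c_2-C_*+\frac d2\Big]\frac{yz}{r^2}=(1.6d+2.4)\frac{yz}{r^2}.
\]
For the last term of \eqref{Gp}, note that $\dot\eta/\eta=\beta y-\frac d2(1-z)\le0$. Since $r\,dr=-r_0^2(1+z)^{-2}dz$,
\begin{align*}
\Omega\psi&\le\eta\,(1+z)^2\int_0^z\frac{s\,ds}{(1+s)^2}
=\eta z^2\int_0^1\frac{s(1+z)^2}{(1+sz)^2}\,ds\\
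&\le(4\log2-2)\,\eta z^2<0.8\,\frac{z\xi}r .
\end{align*}
Here we used that the last integrand increases with $z$. As $|\omega'|=4\sigma yV/r\le4Ay\Omega/r$, we obtain
\[
|\omega'|\psi\le3.2A\,\frac{yz}{r^2}\,\xi=(1.6d+1.28)\frac{yz}{r^2}\,\xi .
\]
This proves the claim.

Green's formula gives $\int_0^\rho m\phi_0G=-m\phi_0\xi(\rho)\ge0$. But the same integral equals $-\int_0^\rho SG'<0$. Hence $S>0$ on $(0,r_0]$. Finally,
\[
-m\phi_0'=\int_0^r\omega S'=\omega S-\int_0^r\omega'S>0. \qedhere
\]
\end{proof}

\begin{lem}\label{outside}
On $[r_0,\infty)$ we have $\phi_\infty'>0$ and $\int_r^\infty m\phi_\infty>0$.
\end{lem}

\begin{proof}
We compare with the potential $C_*\Omega$. Let $\lambda=C_*-c_0=1.7d+0.8$, and let $\Psi$ be the solution of
\[
(1-s^2)\Psi''-d\,s\,\Psi'+\lambda\Psi=0
\]
that is regular at $s=1$, with $\Psi(1)=1$. Put $\Pi=\Psi'$, $w=(1-s^2)^{d/2}$ and $\lambda'=\lambda-d<d+2$. Then $\Pi(1)>0$ and $(w(1-s^2)\Pi')'=-\lambda'w\Pi$. The function $s$ solves the same equation with $d+2$ in place of $\lambda'$. Hence
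\begin{align*}
w(1-s^2)\Pi'&=\lambda'\int_s^1w\Pi,\\
w(1-s^2)(\Pi-s\Pi')&=(d+2-\lambda')\int_s^1s'w\Pi\,ds' .
\end{align*}
These identities are incompatible at a largest zero of $\Pi$ in $[0,1)$. So $\Pi$ is positive and increasing on $[0,1]$. We have $\int_0^1sw=1/(d+2)$ and $\int_0^1w\le2/3$. By Chebyshev's integral inequality,
\[
0<\frac{\Pi'(0)}{\Pi(0)}\le\frac{2(d+2)\lambda'}{3(d+2-\lambda')}<\lambda .
\]
The last inequality is $1.4d^2+4.4d+3.2<1.53d^2+6.84d+2.88$. Since $\Pi'(0)=-\lambda\Psi(0)$, we conclude that
\begin{equation}\label{leg}
0<-\Psi(0)<\Psi'(0),
\end{equation}
and that $\Psi$ has exactly one zero in $[0,1]$.

For $r\ge r_0$, the function $\tilde U=(1+z)^{(d-2)/2}\Psi(-z)$ solves $-\Delta\tilde U=C_*\Omega\tilde U$. Thus $\tilde\phi=\tilde U/R$ solves \eqref{hom} with $\omega$ replaced by
\[
\tilde\omega=C_*\Omega+1-V>\omega .
\]
By \eqref{leg} and $\kappa\le2$, at $r_0$ we have $rR\tilde\phi'=\Psi'(0)+\frac\kappa2\Psi(0)>0$. The function $m\tilde\phi'$ increases up to the zero of $\tilde\phi$, and then decreases to $0$. Hence $\tilde\phi'>0$ on $[r_0,\infty)$.

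For large $r$ we have $m\phi_\infty'=\int_r^\infty m\omega\phi_\infty>0$ and
\[
m(\phi_\infty\tilde\phi'-\tilde\phi\phi_\infty')=\int_r^\infty m(\tilde\omega-\omega)\phi_\infty\tilde\phi>0 .
\]
So $Y=\phi_\infty/(m\phi_\infty')$ exceeds $\tilde Y=\tilde\phi/(m\tilde\phi')$ for large $r$. These functions solve
\[
Y'=m^{-1}+m\omega Y^2,\qquad \tilde Y'=m^{-1}+m\tilde\omega\tilde Y^2,
\]
so the inequality $Y>\tilde Y$ persists as $r$ decreases. At a largest zero of $\phi_\infty'$ in $[r_0,\infty)$ we would have $Y\to-\infty$, while $\tilde Y$ stays finite. Hence $\phi_\infty'>0$ on $[r_0,\infty)$. Finally, by \eqref{hom},
\[
\int_r^\infty m\phi_\infty=\frac{m\phi_\infty'}\omega(r)+\int_r^\infty m\phi_\infty'\,(1/\omega)'>0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{radial}]
Suppose that $u\ne0$. We may assume $c\in\{0,1\}$. Testing the equation against $R$ and $R_1$ gives
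\begin{equation}\label{mom}
\begin{gathered}
\ip uR=0,\qquad 2\sigma\ip u{VR}=cM,\\
\alpha\beta\ip u{yR}=c\big(\tfrac d2-\beta\big)M\ge0 .
\end{gathered}
\end{equation}
The function $h=u/R$ is regular at $0$ and solves $\Delta_Rh+\omega h=c$. Near infinity, $u$ is a multiple of $U$ plus an exponentially decaying particular solution; the other homogeneous solution is excluded by our assumptions on $u$. Hence $m(h'\phi_\infty-h\phi_\infty')\to0$.

Suppose that $h'(\rho)=0$ for some $\rho>0$. Green's formula gives
\[
h(\rho)=\frac{c\,S(\rho)}{-m\phi_0'(\rho)}\quad\text{if }\rho\le r_0,\qquad
h(\rho)=\frac{c\int_\rho^\infty m\phi_\infty}{m\phi_\infty'(\rho)}\quad\text{if }\rho\ge r_0 .
\]
By Lemmas \ref{inside} and \ref{outside}, $h(\rho)$ is a positive multiple of $c$.

If $c=0$, a critical point would force $h\equiv0$. So $h$ is strictly monotone and has a single zero $r_1$. Then $\ip u{(V-V(r_1))R}\ne0$, contrary to \eqref{mom}.

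If $c=1$, every critical value of $h$ in $r>0$ is positive. Hence $\{r>0:h>0\}$ is an interval $(r_1,r_2)$, with $0\le r_1<r_2\le\infty$. By the convexity in Lemma \ref{mono}, there are $b\ge0$ and $b'\in\R$ such that $V+by-b'$ is negative on $(r_1,r_2)$ and positive outside $[r_1,r_2]$. Indeed, use the chord through the two endpoints if $r_2<\infty$, and take $b=0$ otherwise. Then $\ip u{(V+by-b')R}<0$. By \eqref{mom}, this quantity is positive.
\end{proof}

\subsection{Proof of Theorem \ref{T1}(b)}

We first claim that
\begin{equation}\label{count}
\parbox{0.8\textwidth}{$\calB_+$ is positive definite on a subspace of $\calE\cap R^\perp$ of codimension $d+1$.}
\end{equation}
Let $B$ be the compression of $L_+$ to the radial functions in $L^2\cap R^\perp$. Its essential spectrum is $[1,\infty)$. By the min-max principle, it has at most one eigenvalue in $(-\infty,0]$. It has one, since $\ip{L_+\Lambda R}{\Lambda R}\le0$ by \eqref{poh}. Let $\chi$ be the eigenfunction, which decays exponentially.

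By Proposition \ref{radial}, $B$ has no eigenvalue in $(0,1)$. By density, $\calB_+\ge0$ on the radial functions in $\calE\cap\{R,\chi\}^\perp$. If $\calB_+(u)=0$ for such a function, then $(L_+-1)u=aR+b\chi$ for some $a,b$. Pairing with $\chi$ gives $b=0$, and Proposition \ref{radial} with $\alpha=1$ gives $u=0$. Together with Lemma \ref{index}, this proves \eqref{count}.

We finish with a dimension count in the spirit of \cite{Per,Sch}. Let $(u,v)$ be an eigenfunction with $0<\mu<1$, or an endpoint state with $\mu=1$. In the second case,
\[
(-\Delta+2)(u-v)\quad\text{and}\quad\Delta(u+v)
\]
decay exponentially. Hence $u-v\in H^1$ and $u+v\in\calE$. (For $d=2$, boundedness forces $\int\Delta(u+v)=0$, so that $\nabla(u+v)=O(r^{-2})$.) In both cases $(u,v)$ lies in the kernel of the bilinear form of $\calQ_\mu$. Also $u\ne0$ and $u\perp R$, by \eqref{sys}.

By \eqref{shift} and Lemma \ref{index},
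\begin{equation}\label{lower}
\calQ_\mu(f_1,f_2)\ge\calB_+(f_1)\qquad\text{whenever }f_1\perp R .
\end{equation}
Let $Z\subset R^\perp$ be the span of $\Lambda R,\partial_1R,\dots,\partial_dR$. By \eqref{ids} and \eqref{poh}, $\ip{L_+f}f\le0$ on $Z$. Hence, for a small fixed $\epsilon>0$, all $a\in\R$ and all $f\in Z\setminus\{0\}$,
\[
\calQ_\mu(au+f,\,av+\epsilon f)=\calQ_\mu(f,\epsilon f)<0 .
\]
By \eqref{lower}, this shows that $u\notin Z$, and that $\calB_+\le0$ on $\R u+Z$. That space has dimension $d+2$, contrary to \eqref{count}. \qed

\section{Other Problems}\label{s5}

\subsection{Subcritical Powers}

\begin{proof}[Proof of Theorem \ref{T1}(c)]
Let $\sigma<2/d$. We first show that it suffices to find radial $u,v\in H^1$ with $u\perp R$ and $\calQ_1(u,v)<0$.

Let $\mu$ be the infimum of $\ip{L_+u}u+\ip{L_-v}v$ over radial $u,v\in H^1\cap R^\perp$ with $2\ip uv=1$. Coercivity gives $\mu>0$, and a pair as above gives $\mu<1$, by \eqref{shift}. On this subspace $\calQ_\mu\ge0$. Moreover, $\calQ_\mu$ is the square of an equivalent $H^1\times H^1$ norm minus a weakly continuous form. A minimizing sequence therefore has a nonzero weak limit with $\calQ_\mu(u,v)=0$. This limit solves
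\[
L_+u=\mu v+cR,\qquad L_-v=\mu u+c'R .
\]
Pairing the second equation with $R$ gives $c'=0$. Then $(u,v+cR/\mu)$ solves \eqref{sys}.

\emph{The case $d\ge3$.} Take $u=\Lambda R$ and $v=-\frac14|x|^2R$, so that $L_-v=u$. By \eqref{poh} and Heisenberg's inequality,
\[
\calQ_1(u,v)=\frac{d(2\beta-d)}{\beta\kappa}M-\frac14\|xR\|^2
\le dM\Big(\frac{2\beta-d}{\beta\kappa}-\frac\kappa{16}\Big).
\]
With $s=2\beta-d>0$, the right side is negative if $32s<(s+d)(s+2)^2$. This holds, because
\[
(s+3)(s+2)^2-32s=s^3+(7s^2-16s+12)>0 .
\]

\emph{The case $d=2$.} Here $0<\sigma<1$, $\|\nabla R\|^2=\sigma M$ and $\int VR^2=(1+\sigma)M$. Put
\[
a=\frac1M\int R=\frac1M\int VR,\qquad b=2\sigma(1-\sigma)\le\tfrac12 .
\]
Take $v=1-aR$ and $u=v-a\Lambda R$. Both lie in $\calE\cap R^\perp$. The Cauchy--Schwarz inequality gives $(1+\sigma)\int V>a^2M$. Hence
\begin{align*}
\calB_+(v)+\calB_-(v)&=2\sigma a^2M-2(1+\sigma)\Big[\int V-2a^2M+(1+\sigma)a^2M\Big]\\
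&<ba^2M .
\end{align*}
Integration by parts gives $(1+2\sigma)\int V\Lambda R=(2\sigma-1)aM$. With \eqref{ids} and \eqref{poh}, this yields
\[
\calB_+(v,\Lambda R)=(1-b)aM,\qquad \ip{L_+\Lambda R}{\Lambda R}=bM,
\]
where $\calB_+(\cdot,\cdot)$ is the bilinear form of $\calB_+$. Therefore
\[
\calQ_1(u,v)<a^2M\,[b-2(1-b)+b]\le0 .
\]
Finally, approximate $v$ in $\calE$ by radial functions in $H^1\cap R^\perp$, keeping $u-v$ fixed.
\end{proof}

\subsection{A Ground State with an Embedded Eigenvalue}\label{s52}

We now prove Theorem \ref{T2}; the notation of the previous sections is released, except for $R$ and $L_\pm$. The soliton will be nearly constant in a ball and will solve $\Delta R=R$ outside it, with a thin layer in between. Two parameters are then tuned to match an eigenfunction across the layer.

\subsubsection*{Step 1: The parameters}
Let $K$ be a positive, decaying, radial solution of $\Delta K=K$ in $r>0$, and let $k_0=-K'/K$. Then $k_0(0+)=\infty$ and $k_0(\infty)=1$. Also $k_0'<0$, because $r^{d-1}K^2k_0'$ tends to $0$ at infinity and has derivative $(d-1)r^{d-3}K^2k_0>0$.

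Put $\tilde K(r)=K(\sqrt{1+\mu}\,r)$. The function $r^{d-1}K^2(\tilde K/K)'$ increases to $0$, so
\[
b:=(\log(\tilde K/K))'<0 .
\]
Since $d\ge2$, the positive function $H=\tilde K/|K'|$ tends to zero at both $0$ and $\infty$. Fix $a_1<a_2$ with $H'(a_1)>0>H'(a_2)$.

For $W\in\R$, let $\Psi_W$ be the radial solution of $\Delta\Psi=W\Psi$ with $\Psi(0)=1$. Let $\rho_W\le\infty$ be its first zero. On $[0,\rho_W)$ define
\[
T_W(r)=\frac{1}{r^{d-1}\Psi_W(r)}\int_0^rs^{d-1}\Psi_W(s)\,ds .
\]
Then $\Psi_W'=WT_W\Psi_W$ and $T_W'=1-(d-1)T_W/r-WT_W^2$. We have $T_W'(0)=1/d$, and $T_W''>0$ at any zero of $T_W'$. Hence $T_W'>0$.

For $a\in[a_1,a_2]$ and $0<\tau<\rho_{-1}$, set
\begin{gather*}
\gamma=\tau/a,\qquad \eta=\mu/\gamma,\qquad W=\eta^2-\gamma^2,\\
\Theta(a,\tau)=\frac{\mu^2}{\gamma^2+\eta^2}\big(T_{\eta^2}(a)-T_{-\gamma^2}(a)\big).
\end{gather*}
Note that $a<\rho_{-\gamma^2}\le\rho_W$. Uniformly in $a$, we have $\Theta\to0$ as $\tau\to0$, and $\Theta\to-\infty$ as $\tau\to\rho_{-1}$. Fix $\tau_1<\tau_2$ such that
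\[
\Theta(a,\tau_2)<b(a)<\Theta(a,\tau_1)\qquad\text{for all }a\in[a_1,a_2].
\]
From now on $(a,\tau)$ ranges over $[a_1,a_2]\times[\tau_1,\tau_2]$, and all estimates are uniform on this rectangle.

\subsubsection*{Step 2: The nonlinearity and its soliton}
Let $\chi$ be smooth, with $0\le\chi\le1$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. Let $\chi_1\ge0$ be smooth, supported in $[-\frac12,0]$, with integral $1$. For small $\delta>0$, put
\[
\Gamma=k_0(a)^2-\delta^2T_W(a)^2>1 .
\]
For $\epsilon>0$ small depending on $\delta$, define
\[
f(w)=-w+\chi\Big(\frac{w-1}\epsilon\Big)\big[w+\delta-W(w-1)\big]+\frac\Gamma{2\epsilon}\,\chi_1\Big(\frac{w-1}\epsilon\Big),
\]
and $g(w^2)=1+f(w)/w$. Then $g$ is smooth and bounded, it vanishes near $0$, and \eqref{sol} reads $\Delta R+f(R)=0$. We have $f=-w$ for $w\le1-\epsilon$, and $f=\delta-W(w-1)$ for $w\ge1$. In between,
\[
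2\int_{1-\epsilon}^1f=\Gamma+O(\epsilon),\qquad -C\epsilon\le2\int_w^1f\le C .
\]
In this step $\delta$ is fixed, $\epsilon\to0$, and constants may depend on $\delta$.

Let $R$ be any positive solution tending to zero. By \cite{GNN}, after a translation it is radial and strictly decreasing. Clearly $R(0)>1-\epsilon$. Define $\rho'$ by $R(\rho')=1-\epsilon$. Define $\rho$ by $R(\rho)=1$, with $\rho=0$ if $R(0)\le1$. For $r\ge\rho'$, $R$ is a multiple of $K$. If $\rho>0$, then on $[0,\rho]$ the function $f(R)$ is positive and solves $\Delta f(R)=Wf(R)$. So $\rho<\rho_W$ and $f(R)=\delta\Psi_W/\Psi_W(\rho)$ there; in particular $\rho$ determines $R$. In all cases,
\[
|R'(\rho)|=\delta T_W(\rho),\qquad |R'(\rho')|=(1-\epsilon)k_0(\rho').
\]

We claim that $\rho\to a$. The energy $E=R'^2-2\int_R^1f$ satisfies $E'=-2(d-1)R'^2/r$. Where $1-\epsilon\le R\le1-\epsilon/2$, $f$ is bounded, so the monotonicity of $E$ gives $R'^2\ge1/2$. Where $1-\epsilon/2\le R\le1$, we have $f\ge\delta/2$, which gives $|R'|\ge\delta(r-\rho)/(2d)$. Hence $\rho'-\rho=O(\sqrt\epsilon)$.

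Next, $E(\rho')\le E(\rho)$ gives $(1-\epsilon)^2k_0(\rho')^2\le\delta^2T_W(\rho)^2+C$. As $k_0(0+)=\infty$, the radius $\rho$ is bounded away from $0$. Integrating the identity
\[
\big((r^{d-1}R')^2\big)'=-2r^{2d-2}f(R)R'
\]
from $\rho'$ shows that $|R'|\le C$ on $[\rho,\rho']$. Thus $E(\rho)-E(\rho')=O(\epsilon)$, which means that
\[
G(\rho):=\delta^2T_W(\rho)^2+\Gamma-k_0(\rho)^2=o(1).
\]
Since $G'>0$ and $G(a)=0$, the claim follows.

Conversely, for $\rho$ near $a$, take the solution in the ball with $R(\rho)=1$ described above. Continue it across the layer with $w=R$ as the independent variable:
\[
\frac{dr}{dw}=-\Big(E+2\int_w^1f\Big)^{-1/2},\qquad
\frac{dE}{dw}=\frac{2(d-1)}r\Big(E+2\int_w^1f\Big)^{1/2}.
\]
Near $(r,E)=(a,\delta^2T_W(a)^2)$, the right sides and their derivatives in $(r,E)$ are bounded uniformly in $\epsilon$. So the map across the layer is within $O(\epsilon)$ of the identity in $C^1$. The condition $|R'(\rho')|=(1-\epsilon)k_0(\rho')$ for decay therefore reads $G(\rho)+O(\epsilon)=0$, with the error measured in $C^1$. This has exactly one root near $a$.

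We conclude that $R$ exists and is unique, and that $\rho$ depends continuously on $(a,\tau)$. Moreover $\rho'-\rho=O(\epsilon)$, and $c\le|R'|\le C$ on $[\rho,\rho']$ for some $c>0$.

\subsubsection*{Step 3: The eigenfunction}
Let $\varphi=-R'$, so that $L_+\varphi=-(d-1)\varphi/r^2$. For radial $(u,v)$, put
\[
\zeta=u/\varphi,\qquad \theta=v/R,\qquad P=r^{d-1}\varphi^2\zeta',\qquad J=r^{d-1}R^2\theta' .
\]
Then \eqref{sys} becomes
\[
P'=-\mu r^{d-1}\varphi R\,\theta-(d-1)r^{d-3}\varphi^2\zeta,\qquad
J'=-\mu r^{d-1}\varphi R\,\zeta .
\]
This first order system for $(\zeta,\theta,P,J)$ involves neither $f$ nor $f'$. Its coefficients are bounded in the layer, so its transfer matrix across the layer is $I+O(\epsilon)$.

For $r\ge\rho'$ we have $L_\pm=-\Delta+1$, and $(u,v)=(-\tilde K,\tilde K)$ solves \eqref{sys}. Continue this solution inward to $\rho$. As $\epsilon\to0$, its data at $\rho$ converge to limits independent of $\delta$:
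\begin{align*}
\theta&\to\tilde K(a),& J_{\rm out}&\to a^{d-1}\tilde K(a)\,b(a),\\
\zeta&\to-K(a)H(a),& P_{\rm out}&\to-a^{d-1}\frac{K'(a)^2}{K(a)}H'(a).
\end{align*}

In the ball $r\le\rho$ we have $L_+=-\Delta+W$ and $L_-=-\Delta+O(\delta)$. There we take the regular solution of \eqref{sys} with the same values of $u$ and $v$ at $\rho$. These values are $u=\delta T_W(\rho)\zeta$ and $v=\theta$. To see that this solution exists, consider the limiting system
\[
(-\Delta+W)u=\mu v,\qquad -\Delta v=\mu u .
\]
Its regular radial solutions are spanned by
\[
(\gamma^2/\mu,\,1)\,\Psi_{-\gamma^2}\quad\text{and}\quad(-\eta^2/\mu,\,1)\,\Psi_{\eta^2}.
\]
Neither $\Psi_{-\gamma^2}$ nor $\Psi_{\eta^2}$ vanishes at $a$. So the radial Dirichlet problem is uniquely solvable, and it remains so for small $\delta$ and $\epsilon$. For the boundary values $(u,v)=(0,1)$, the limiting solution has $v'(a)=\Theta(a,\tau)$.

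Since $\varphi(\rho)$ and $\varphi'(\rho)$ are $O(\delta)$, letting first $\epsilon\to0$ and then $\delta\to0$ gives
\begin{align*}
P_{\rm in}&=\rho^{d-1}(\varphi u'-\varphi'u)\to0,\\
J_{\rm in}&=\rho^{d-1}(v'+\varphi v)\to a^{d-1}\tilde K(a)\,\Theta(a,\tau).
\end{align*}
Fix $\delta$ small, and then $\epsilon$ small. By Step 1, the continuous function $P_{\rm out}-P_{\rm in}$ has opposite signs on the sides $a=a_1$ and $a=a_2$ of the rectangle. Likewise $J_{\rm out}-J_{\rm in}$ has opposite signs on the sides $\tau=\tau_1$ and $\tau=\tau_2$. By the Poincar\'e--Miranda theorem, both vanish at some $(a,\tau)$.

For these parameters, the inner and outer solutions agree to first order at $\rho$. They form a nonzero, smooth, exponentially decaying solution of \eqref{sys} on $\R^d$. This proves Theorem \ref{T2}. \qed

\section{Discussion}

For power nonlinearities in dimensions $d\ge2$, the matrix Hamiltonian is admissible exactly when $\sigma\ge2/d$. In particular, the conclusion of \cite{MS} for the $3d$ cubic equation holds throughout this range and needs no computer. For $\sigma<2/d$ we have produced one internal mode. We have not counted the internal modes, nor located the powers at which endpoint states occur.

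The argument for $\ell\ge1$ in Section \ref{s3} uses only $R>0$, $R'<0$ and the decay of the potentials. Thus, for any smooth $g$ with $g(0)=0$, eigenfunctions with $\mu>1$ are radial, and Theorem \ref{T2} shows that radial ones do occur. The nonlinearity constructed there is not monotone. We do not know whether monotonicity of $g$ alone excludes them.

\end{document}
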